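\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Harmonic growth of the Grigorchuk group]{Sublinear harmonic functions
and a Liouville theorem for the first Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{31C20, 20F65, 20E08, 60B15}
\keywords{discrete Laplacian, harmonic growth, Liouville theorem,
Grigorchuk group, random walks, entropy}

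\begin{abstract}
We determine the harmonic growth exponent of the first Grigorchuk group.
For every symmetric, finitely supported, generating measure, it equals the
volume growth exponent $\alpha=0.7674\ldots$ We show that a harmonic function
which is $o((R/\log R)^\alpha)$ on the ball of radius $R$ is constant.
Conversely, for each $\beta\in[\alpha,1)$ we construct a harmonic function
whose growth is of exact order $R^\beta$. The proofs combine an entropy bound
for second order differences with potential theory on the linear Schreier
graphs of the group.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The growth of harmonic functions reflects the large scale geometry of a
finitely generated group. Two thresholds are classical. Every infinite group
carries a non-constant harmonic function of at most linear growth, a fact
which enters the analytic proofs of Gromov's theorem \cite{Kl,ST}. On a group
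of subexponential growth, every bounded harmonic function is constant
\cite{Av,KV}. Much less is known between these thresholds. Benjamini,
Duminil-Copin, Kozma and Yadin \cite{BDKY2} call \emph{harmonic growth} the
smallest growth rate of a non-constant harmonic function. They show that it is
linear for $\Z_2\wr\Z$ and logarithmic for $\Z_2\wr\Z^2$. They ask which groups
have no sublinear harmonic functions, whether the harmonic growth depends on
the generators, and whether it is followed by a gap, as it is in $\Z^d$. Here
we treat the case of the first Grigorchuk group $G$, the basic example of a
group of intermediate growth \cite{Gr}, and we answer the three questions for
this group at the level of exponents.

A few definitions are needed to state the results. Let $\ell$ be the word length
on $G$ and let $\mu$ be a symmetric probability measure whose support is finite
and generates $G$. A function $f:G\to\R$ is \emph{harmonic} if
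\[
\Delta f(g):=\sum_{s}\mu(s)\big(f(g)-f(gs)\big)=0,\quad\text{for all }g\in G.
\]
Its growth is measured by $M_f(R):=\max\{|f(g)|,\ \ell(g)\le R\}$. We denote by
$\lambda=2.4675\ldots$ the real root of $X^3-X^2-2X-4$ and we set
\[
\alpha:=\frac{\log 2}{\log\lambda}=0.7674\ldots
\]
By the works of Bartholdi \cite{Ba} and of Erschler and Zheng \cite{EZ}, the
ball of radius $R$ in $G$ has $\exp(R^{\alpha+o(1)})$ elements. It turns out that
the same number governs harmonic functions. For every $\mu$ as above:

\begin{itemize}
\item We prove that a harmonic function with $M_f(R)=o((R/\log R)^\alpha)$ is
constant, see Theorem \ref{t:liouville}.
\item For each $\beta\in[\alpha,1)$, we construct a harmonic function with
$M_f(R)\asymp R^\beta$, see Theorem \ref{t:existence}.
\item We conclude that the growth exponents smaller than $1$ of non-constant
harmonic functions fill exactly the interval $[\alpha,1)$, see Corollary
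\ref{c:exponents}.
\end{itemize}

To our knowledge, only general bounds were available for $G$. The upper bound
on the exponent was $1$. The entropy method of \cite{EK,BDKY1}, together with
the estimate $O(\sqrt n)$ for the entropy of the random walk (see
\cite{Ka,AAMV}), gives the lower bound $1/3$. This method controls first order
differences. Even with the speed estimate proved below, it stops at
$\alpha/2$, see Remark \ref{r:firstorder}.

We apply it to \emph{second} order differences instead, taken along
commuting subgroups of $G$. Conditional independence then squares the gain. It
follows that a slowly growing harmonic function is additive over the $2^k$
subtrees of level $k$. Each summand lives on a graph which is one-dimensional
up to the scale $2^k$, so that a non-zero gradient forces a total oscillation
of order $2^k$. Finally, all the oscillations can be collected by elements of
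length $O(\lambda^k)$.

This last point rests on a substitution of Bartholdi and Erschler \cite{BE},
which is also central in \cite{EZ}. We combine it with the classical double
commutator trick. Commutator recursions were used by Bradford \cite{Br} to
bound diameters in branch groups. The control of sections by traverses of a
linear Schreier graph is known as well, e.g., \cite{AAMV,BNZ}, and we include
the form that we need.

Two questions are not settled here. We do not know whether the logarithm can be
removed from the Liouville theorem. Moreover, our results do not decide whether
$G$ carries a non-constant positive harmonic function, as asked by Amir and
Kozma \cite{AK}.

Section \ref{s:notation} collects the notation and the facts about $G$ that we
quote. Section \ref{s:length} bounds the length of an element by the lengths
of its sections. This is applied to the random walk in Section \ref{s:walk}.
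Additivity is established in Section \ref{s:additive} and the Liouville theorem
in Section \ref{s:liouville}. The examples are built in Section
\ref{s:construction}. Three elementary elliptic estimates are proved in
Appendix \ref{s:appendix}.

\section{Notation}\label{s:notation}

\subsection{The Grigorchuk group}
Let $T_k:=\{0,1\}^k$ be the level $k$ of the rooted binary tree. Automorphisms
act on the right. The \emph{section} $g|_v$ of $g$ at a vertex $v$ is defined by
$(vw)g=(vg)(w\,g|_v)$. It satisfies $(gh)|_v=g|_v\,h|_{vg}$. We write
$(g_0,g_1)$ for the automorphism which fixes $T_1$ and has sections $g_0,g_1$.
The group $G$ is generated by the automorphism $a$, which changes the first
letter of a word, and by
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
The length $\ell$ refers to these four generators. We set $\eta:=2/\lambda$, so
that $\eta^3+\eta^2+\eta=2$. We shall use the following facts. For the first
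two and for \eqref{e:contr1} we refer to \cite[Chapter VIII]{dlH}.

\begin{enumerate}[{\rm (G1)}]
\item $G$ is an infinite torsion group. The generators are involutions and
$\{1,b,c,d\}$ is a subgroup.
\item The normal closure $K$ of $(ab)^2$ has index $16$. It contains $(x,y)$
for all $x,y\in K$.
\item For $k\ge1$, the Schreier graph of $T_k$ is a path, up to loops and
multiple edges. Its ends are $o_k:=1^k$ and $o_k':=1^{k-1}0$, see \cite{BG}.
\item There are a word length $\|\cdot\|$, with positive weights on the
generators, and a constant $C$ such that $\|g|_0\|+\|g|_1\|\le\eta\|g\|+C$ for
all $g\in G$, see \cite{Ba}.
\item The substitution $a\mapsto aca$, $b\mapsto d$, $c\mapsto b$, $d\mapsto c$
defines an endomorphism $\sigma$ of $G$, see \cite{Ly}.
\end{enumerate}

The basic contraction property reads
\begin{equation}\label{e:contr1}
\ell(g|_v)\le 2^{-k}\ell(g)+1,\quad\text{for } v\in T_k,
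\end{equation}
and the iteration of (G4) gives
\begin{equation}\label{e:contr2}
2^{-k}\sum_{v\in T_k}\ell(g|_v)\le C\big(\lambda^{-k}\ell(g)+1\big).
\end{equation}
The sections of the generators at level $k\ge1$ are read from the definition:

\begin{enumerate}[{\rm (G6)}]
\item[{\rm (G6)}] The elements $b,c,d$ fix $o_k$ and $o'_k$. Their sections are,
in some order, $b,c,d$ at $o_k$ and $a,a,1$ at $o'_k$. All other sections of
generators at level $k$ are trivial.
\end{enumerate}

Given $x\in K$ and a vertex $v$, let $v*x$ be the automorphism which acts as $x$
below $v$ and trivially elsewhere. It belongs to $K$ by (G2), and
\begin{equation}\label{e:conj}
g^{-1}(v*x)g=(vg)*\big((g|_v)^{-1}\,x\,g|_v\big),\quad\text{for } g\in G.
\end{equation}
For $V\subset T_k$ we set $V*x:=\prod_{v\in V}v*x$. The group
$K_k:=\prod_{v\in T_k}v*K$ is normal and of finite index in $G$. One checks on
the generators that $\sigma(g)=(\pi(g),g)$, where $\pi$ is a homomorphism with
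$\pi(b)=1$. Hence $\pi$ vanishes on $K$ and
\begin{equation}\label{e:sigma}
\sigma(x)=(1,x),\quad\text{for } x\in K.
\end{equation}

\subsection{The Laplacian on a Schreier graph}
A probability measure on $G$ is called \emph{admissible} if it is symmetric and
if its support is finite and generates $G$. We fix an admissible measure $\mu$
and set $D:=\max\{\ell(s),\ s\in\supp\mu\}$. A \emph{lazy power} of $\mu$ is a
measure $((\delta_1+\mu)/2)^{*p}$ with $p\ge1$. It is admissible, its support
contains any given finite set when $p$ is large, and $\mu$-harmonic functions
are harmonic for it.

Let $Y$ be a transitive right $G$-set. We denote by $\operatorname{dist}$ the
distance in its Schreier graph with respect to $a,b,c,d$. For
$\varphi,\psi:Y\to\R$, we set
\begin{gather*}
\Delta\varphi(y):=\sum_s\mu(s)\big(\varphi(y)-\varphi(ys)\big),\qquad
|\nabla\varphi|(y):=\max_{s\in\supp\mu}|\varphi(y)-\varphi(ys)|,\\
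\Ec(\varphi,\psi):=\frac12\sum_{y,s}\mu(s)
\big(\varphi(y)-\varphi(ys)\big)\big(\psi(y)-\psi(ys)\big).
\end{gather*}
If $\psi$ has finite support, then $\Ec(\varphi,\psi)=\sum_Y\psi\,\Delta\varphi$.
In particular, for a finite set $A$,
\begin{equation}\label{e:green}
\sum_{y\in A}\Delta\varphi(y)
=\sum_{y\in A}\ \sum_{s,\ ys\notin A}\mu(s)\big(\varphi(y)-\varphi(ys)\big).
\end{equation}
If $Y$ is finite, the kernel of $\Delta$ consists of the constants and its range
of the functions with zero sum.

The letters $C$ and $\gamma$ stand for a large and a small positive constant.
They may depend on the measure and change from line to line. They are uniform in
the running level $k$.

\section{Word length and lengths of sections}\label{s:length}

In this section we show that $2^k$ bounded sections can be prescribed at the
cost of $O(\lambda^k)$ letters. The first step concerns equal sections. It is
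a reformulation of a construction of \cite{BE}.

\begin{lemma}\label{l:diagonal}
For each $k\ge1$ there is a partition $T_k=T_k^0\sqcup T_k^1$ with the following
property. Given $x\in K$ and $i\in\{0,1\}$, there is $g\in G$ which fixes $T_k$
pointwise and satisfies
\[
g|_v=x\ \text{ for all } v\in T_k^i,\qquad \ell(g)\le C_x\lambda^k.
\]
\end{lemma}

\begin{proof}
Consider words in the three blocks $ab,ac,ad$ and the substitution
\[
\zeta(ab):=ab\,ad\,ac,\qquad \zeta(ac):=ab\,ab,\qquad \zeta(ad):=ac\,ac.
\]
If the blocks $ab,ac,ad$ receive the weights $1,\eta,\eta^2$, then $\zeta$
multiplies the weight of every word by $\lambda$. In $G$ we have
\[
\zeta(ab)=(b,aba)a,\qquad \zeta(ac)=(ca,ac),\qquad \zeta(ad)=(da,ad).
\]
Conjugation by the tree automorphism $(a,1)$ turns these elements into
$(ab,ab)a$, $(ac,ac)$ and $(ad,ad)$. Call a word $w$ \emph{even} if it contains
each block an even number of times. Since $a$ commutes with every $(h,h)$, an
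even word satisfies $\zeta(w)=(awa,w)$. Moreover, $\zeta(w)$ is even again. By
induction, $\zeta^k(w)$ fixes $T_k$ and has section $w$ on a set $T_k^0$ and
section $awa$ on its complement $T_k^1$. These sets do not depend on $w$.

The blocks generate $G$ as a group, because $(ab)^{-1}ac=d$. They generate it as
a monoid, because $G$ is a torsion group. Every element of $K$ is a product of
squares and is therefore represented by an even word. We take $g=\zeta^k(w)$,
where $w$ is an even word representing $x$ if $i=0$ and $axa$ if $i=1$.
\end{proof}

\begin{proposition}\label{p:length}
For all $g\in G$ and $k\ge0$,
\begin{equation}\label{e:length}
\ell(g)\le C\lambda^k\Big(1+\max_{v\in T_k}\ell(g|_v)\Big).
\end{equation}
\end{proposition}

\begin{proof}
The group $K/[K,K]$ is a finitely generated abelian torsion group. Hence $[K,K]$
has finite index in $G$. In particular it is non-trivial and finitely generated.
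Choose a finite symmetric set $S$ of commutators of elements of $K$ which
generates $[K,K]$. Some element of $S$ moves a vertex, say of level $m_0$. After
adding finitely many conjugates to $S$, every vertex of level at least $m_0$ is
moved by an element of $S$. Set
\[
L_k:=\max\{\ell(V*t),\ V\subset T_k,\ t\in S\}.
\]
We first prove that $L_k\le C\lambda^k$.

Fix $m\ge m_0$ with $8\cdot2^m<\lambda^m$. Let $t=[x,y]\in S$ and $u\in T_m$, and
take $s\in S$ with $us\neq u$. The element $s^{-1}(u*x)^{-1}s$ acts only below
$us$, so it commutes with $u*K$. Therefore
\[
u*t=[z,u*y],\quad\text{where } z:=(u*x)\,s^{-1}(u*x)^{-1}s.
\]
This expresses $u*t$ as a product of four elements $h^{-1}s^{\pm1}h$ with
$h\in K$. As $t$ and $u$ vary, only finitely many $h$ occur.

Let $k\ge1$ and $V\subset T_k^i$. If $g$ is the element given by Lemma
\ref{l:diagonal} for $h$ and $i$, then $V*(h^{-1}s^{\pm1}h)=g^{-1}(V*s^{\pm1})g$
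by \eqref{e:conj}. The length of this element is at most $L_k+C\lambda^k$.
Splitting an arbitrary $V\subset T_k$ into two parts, we obtain
$\ell(V*(u*t))\le 8L_k+C\lambda^k$. Now, for $V\subset T_{k+m}$,
\[
V*t=\prod_{u\in T_m}V_u*(u*t),\quad\text{with } V_u:=\{v\in T_k,\ vu\in V\}.
\]
Thus $L_{k+m}\le 8\cdot2^mL_k+C\lambda^k$, and the choice of $m$ gives
$L_k\le C\lambda^k$.

Let $N_k(r)$ be the largest length of an element of $G$ whose sections at level
$k$ have length at most $r$. Let $g$ be such an element, with $k\ge1$. Write
$g|_v=y_vq_v$, where $y_v\in[K,K]$ and $q_v$ lies in a fixed finite transversal.
A subgroup of finite index is undistorted, so $y_v$ is a product of at most
$C(1+r)$ elements of $S$. Hence $y:=\prod_v v*y_v$ is a product of at most
$C(1+r)$ elements of the form $V*t$. The sections of $y^{-1}g$ at level $k$ are
the $q_v$. Its sections at level $k-1$ thus belong to a fixed finite set and
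have length at most some constant $r_*$. This shows
\[
N_k(r)\le C(1+r)\lambda^k+N_{k-1}(r_*).
\]
Since $N_0(r)\le r$, summing a geometric series yields \eqref{e:length}.
\end{proof}

\begin{remark}
The elements $V*t$ are pairwise distinct for a fixed $t\neq1$. So the proposition
also recovers the lower volume bound of \cite{EZ}, in the form
$\exp(\gamma R^\alpha)$. Volume bounds alone would not suffice below, since we
need the length of prescribed elements.
\end{remark}

\section{Potentials on the levels, entropy, and speed}\label{s:walk}

\subsection{The potential of a level}
For $k\ge1$, let $u_k:T_k\to\R$ be a solution of
\[
\Delta u_k=\delta_{o_k}-\delta_{o'_k}.
\]
At large scales this function is a coordinate on the path $T_k$.

\begin{lemma}\label{l:potential}
For all $k\geq 1$ and $v,w\in T_k$,
\[
\gamma\operatorname{dist}(v,w)-C\le|u_k(v)-u_k(w)|\le C\operatorname{dist}(v,w).
\]
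\end{lemma}

\begin{proof}
Write $u=u_k$. If $u(y)>u(ys)$, formula \eqref{e:green} for $A=\{u\ge u(y)\}$
gives $\mu(s)(u(y)-u(ys))\le1$. By symmetry $|\nabla u|\le C$. The upper bound
follows because $\supp\mu$ generates $G$.

Identify $T_k$ with $\{0,\dots,2^k-1\}$, where $o_k=0$. The pairs $(y,ys)$, with
$s\in\supp\mu$, will be called edges. They have length at most $D$. Let $i<j$.
Let $\tilde u$ be equal to $u$ on $[i,j]$, to $u(i)$ on the left of $i$ and to
$u(j)$ on the right of $j$. Then
\[
u(i)-u(j)=\sum\tilde u\,\Delta u=\Ec(u,\tilde u)\ge\Ec_{[i,j]}-C,
\]
where $\Ec_{[i,j]}$ is the part of $\Ec(u,u)$ carried by the edges contained in
$[i,j]$. Indeed, boundedly many other edges contribute, each by a bounded amount.
By \eqref{e:green}, the flux of $u$ across each cut of the path equals $1$. A cut
is crossed by boundedly many edges, so these edges carry an energy at least
$\gamma$. An edge crosses at most $D$ cuts. Hence $\Ec_{[i,j]}\ge\gamma(j-i)-C$.
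\end{proof}

\subsection{Estimates for the random walk}
Let $Z_n$ be the product of $n$ independent elements of law $\mu$. We denote the
Shannon entropy by $H$. The first estimate below is the known bound mentioned in
the introduction.

\begin{proposition}\label{p:walk}
For every admissible measure and all $n\ge2$,
\[
H(Z_n)\le C\sqrt n\quad\text{and}\quad
\PR\big(\ell(Z_n)>Cn^{1/(2\alpha)}\log n\big)\le Cn^{-2}.
\]
\end{proposition}

\begin{proof}
Choose $k$ with $4^{k-1}<n\le4^k$. We may assume that $k$ is large. We claim that
\begin{equation}\label{e:tail}
\PR\big(\ell(Z_n|_v)>r\big)\le Ce^{-\gamma r},\quad
\text{for all } v\in T_k \text{ and } r\ge0.
\end{equation}
Spell each step as a word of length at most $D$ and follow $v$ letter by letter.
By (G6), the section is multiplied by an element of the group $\{1,b,c,d\}$ at
$o_k$, by an element of the group $\{1,a\}$ at $o'_k$, and is unchanged
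elsewhere. Thus $\ell(Z_n|_v)\le 1+P$, where $P$ counts the passages from one end
of $T_k$ to the other.

Let $I$ be the set of vertices within distance $D$ of a fixed middle vertex of
$T_k$, and $J$ the set of vertices within distance $D$ of an end. Consider the
successive trips of the Markov chain $(vZ_i)_{i\geq 0}$ from $I$ to $J$. At least
$P$ of them are completed by time $n$. During a trip, $u_k(vZ_i)$ is a martingale
with bounded increments. By Lemma \ref{l:potential} it varies by at least
$\gamma2^k$. Doob's inequality provides $\delta>0$, independent of $k$, such that,
conditionally on the past, each trip lasts more than $\delta4^k$ with probability
at least $1/2$. No more than $1/\delta$ trips of this duration fit before time
$n$. So $\PR(P\ge j)$ is at most the probability of getting no more than
$1/\delta$ heads in $j$ fair coin tosses. This proves \eqref{e:tail}.

The element $Z_n$ is determined by its action on $T_k$, for which there are at
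most $2^{2^k}$ possibilities, and by its $2^k$ sections. Balls grow at most
exponentially, so each section has bounded entropy by \eqref{e:tail}. Hence
$H(Z_n)\le C2^k$. Again by \eqref{e:tail}, all the sections have length at most
$Ck$ outside an event of probability $Cn^{-2}$. We conclude with Proposition
\ref{p:length}, since $\lambda^k=(2^k)^{1/\alpha}$.
\end{proof}

\section{Additivity of slowly growing harmonic functions}\label{s:additive}

We now turn to second order differences.

\begin{definition}
A function $f:G\to\R$ is \emph{additive} if
\begin{equation}\label{e:second}
f\big((v*x)(w*y)g\big)-f\big((v*x)g\big)-f\big((w*y)g\big)+f(g)=0,
\end{equation}
for all distinct vertices $v,w$ of the same level, all $x,y\in K$ and all
$g\in G$.
\end{definition}

By telescoping, an additive function satisfies
\begin{equation}\label{e:additive}
f\Big(\prod_{v\in V}(v*x_v)\,g\Big)-f(g)
=\sum_{v\in V}\Big(f\big((v*x_v)g\big)-f(g)\Big),
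\end{equation}
for all $V\subset T_k$ and $x_v\in K$.

\begin{proposition}\label{p:additive}
Let $f$ be harmonic with $M_f(R)=o((R/\log R)^\alpha)$. Then $f$ is additive.
\end{proposition}

\begin{proof}
The translates $f(g\,\cdot)$ satisfy the same assumptions. In view of
\eqref{e:conj}, it is enough to prove \eqref{e:second} for $g=1$. We fix $v\neq w$
in $T_j$ and $x,y\in K$. The constants of this proof may depend on these data.

Let $\rho$ be the uniform measure on $\{1,x,y\}$. Let $\theta$ be the law on $K_j$
under which the $2^j$ sections are independent with law $\rho$. Choose a lazy
power $\nu$ of $\mu$ whose support contains that of $\theta$, and write
\[
\nu=\varepsilon\theta+(1-\varepsilon)\nu',
\]
with $0<\varepsilon<1$ and $\nu'$ a probability measure. Take independent
variables $b_i,\kappa_i,\xi_i$, $i\geq 1$, where $b_i$ is Bernoulli of parameter
$\varepsilon$, $\kappa_i$ has law $\theta$ and $\xi_i$ has law $\nu'$. We realize
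the $\nu$-random walk $Z_n$ by using the step $\kappa_i$ if $b_i=1$ and the step
$\xi_i$ otherwise. Then
\[
Z_n=X_nW_n,\quad\text{with } W_n:=\prod_{i\le n,\ b_i=0}\xi_i
\ \text{ and }\ X_n:=\prod_{i\le n,\ b_i=1}W_i\kappa_iW_i^{-1}\in K_j,
\]
the products being taken in increasing order.

Condition on $\omega:=(b_i,\xi_i)_{i\geq 1}$. The $W_i$ are then fixed. For
$u\in T_j$, the section of $W_i\kappa_iW_i^{-1}$ at $u$ is a fixed conjugate of
$\kappa_i|_{uW_i}$. Consequently the sections $X_n|_u$, $u\in T_j$, are
conditionally independent. We denote their conditional laws by $p_{n,u}$.

Set $h_n:=H(X_n\,|\,\omega)$. By Proposition \ref{p:walk}, applied to $\nu$, we
have $h_n\le H(Z_n)\le C\sqrt n$. Let $X'_n$ be built like $X_n$ from the
variables of index at least $2$. Then $X_{n+1}=\xi_1X_n'\xi_1^{-1}$ if $b_1=0$,
and $X_{n+1}=\kappa_1X'_n$ if $b_1=1$. Therefore
\[
h_{n+1}-h_n=\varepsilon\sum_{u\in T_j}\E\big[H(\rho*p_{n,u})-H(p_{n,u})\big].
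\]
The difference $H(\rho*p)-H(p)$ is the $\rho$-average of the relative entropies of
$\delta_z*p$ with respect to $\rho*p$. By Pinsker's inequality and the triangle
inequality, we get
\[
\E\,\|\delta_z*p_{n,u}-p_{n,u}\|_1^2\le C(h_{n+1}-h_n),\quad
\text{for } z\in\{x,y\} \text{ and } u\in T_j.
\]
Since $0\le h_n\le C\sqrt n$, there are infinitely many $n$ with
$h_{n+1}-h_n\le C/\sqrt n$. For such $n$, consider the signed measure
\[
m_n:=(\delta_{v*x}-\delta_1)*(\delta_{w*y}-\delta_1)*\nu^{*n}.
\]
Conditional independence and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:mn}
\|m_n\|_1\le\E\Big[\|\delta_x*p_{n,v}-p_{n,v}\|_1\,
\|\delta_y*p_{n,w}-p_{n,w}\|_1\Big]\le\frac C{\sqrt n}.
\end{equation}

As $f$ is $\nu$-harmonic, the left hand side of \eqref{e:second} at $g=1$ equals
$\sum_hm_n(h)f(h)$. Set $R_n:=C_0n^{1/(2\alpha)}\log n$, with $C_0$ large. The
assumption reads $M_f(R_n)=o(\sqrt n)$. So the ball of radius $R_n$ contributes
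$o(1)$ to the sum, by \eqref{e:mn}. Its complement has $|m_n|$-measure at most
$Cn^{-2}$ by Proposition \ref{p:walk}, while $|f|\le Cn$ on the support of $m_n$.
We let $n$ go to infinity and obtain \eqref{e:second}.
\end{proof}

\begin{remark}\label{r:firstorder}
For a single difference, as in \cite{EK,BDKY1}, the bound which replaces
\eqref{e:mn} is $Cn^{-1/4}$. It shows directly that $f$ is constant, but only when
the growth exponent of $f$ is smaller than $\alpha/2$.
\end{remark}

\section{A Liouville theorem}\label{s:liouville}

In this section we prove that a non-constant additive harmonic function of
polynomial growth grows at least like $R^\alpha$. We fix $k$ such that
$L:=2^k\ge4D$.

\subsection{The graph of a section}
For $v\in T_k$, set
\[
H_v:=\{g\in G,\ vg=v \text{ and } g|_v=1\}.
\]
The map $g\mapsto(vg,g|_v)$ identifies $H_v\backslash G$ with a subset $Y_v$ of
$T_k\times G$, on which $G$ acts by $(u,h)s=(us,h\,s|_u)$. The group $K$ acts
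freely on the left by $x(u,h):=(u,xh)$. This action corresponds to
$g\mapsto(v*x)g$ and commutes with that of $G$. The quotient
$\overline Y_v:=K\backslash Y_v$ has between $L$ and $16L$ points. We set
\[
Y_v(r):=\{(u,h)\in Y_v,\ \ell(h)\le r\}.
\]
This set has at most $C_rL$ points. By \eqref{e:contr1}, its neighborhood of radius
$L$ is contained in $Y_v(r+2)$. In this sense $Y_v$ is one-dimensional at scale
$L$. We shall use the cut-off function
\begin{equation}\label{e:cutoff}
\psi_r:=\min\Big(1,\big(2-4\operatorname{dist}(\cdot,Y_v(r))/L\big)_+\Big).
\end{equation}
It equals $1$ on $Y_v(r)$ and on its $\mu$-neighbors, and $|\nabla\psi_r|\le C/L$.
Its support and the $\mu$-neighbors of its support lie in $Y_v(r+2)$. The next
lemma is proved in Appendix \ref{s:appendix}.

\begin{lemma}\label{l:elliptic}
Let $r\ge0$ and let $\varphi:Y_v\to\R$ be such that $\Delta\varphi$ is a constant
$e$. The following hold with $C_r$ independent of $k$ and $v$.
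\begin{enumerate}[{\rm a)}]
\item If $e=0$, then
$\displaystyle\max_{Y_v(r)}|\varphi|\le\frac{C_r}L\sum_{Y_v(r+2)}|\varphi|$.
\item If $e=0$, then
$\displaystyle\sum_{Y_v(r)}|\nabla\varphi|^2\le
\frac{C_r}L\max_{Y_v(r+2)}|\varphi|^2$.
\item In general,
$\displaystyle\max_{Y_v(r)}|\nabla\varphi|\le
\frac{C_r}L\sum_{Y_v(r+2)}|\nabla\varphi|+C_rL|e|$.
\end{enumerate}
\end{lemma}

\subsection{Decomposition of an additive function}
Let $f$ be an additive harmonic function of at most polynomial growth. For
$v\in T_k$ and $x\in K$, we introduce the harmonic function
\[
\varphi^v_x(g):=f\big((v*x)g\big)-f(g).
\]

\begin{lemma}\label{l:descend}
The function $\varphi_x^v$ is invariant under left multiplication by $H_v$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi^v_x$. By additivity, $\varphi$ is invariant under
\[
N:=\prod_{w\in T_k,\ w\neq v}w*K=K_k\cap H_v.
\]
This subgroup is normal in $K_k$. It is also normal and of finite index in $H_v$.
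Let $h_1,\dots,h_p$ represent its cosets in $H_v$.

Write $g=\kappa t$, with $\kappa\in K_k$ and $t$ in a fixed finite transversal.
Since $h_i$ commutes with $v*K$ and normalizes $N$, we have
$h_i\kappa\in N\kappa h_i$. Thus $Nh_ig=Ngs_i$, where $s_i:=t^{-1}h_it$. It follows
that the average of $\varphi(hgs_i)$ over $i$ is the same for all $h\in H_v$.

The $s_i$ range in a finite set. So there are a lazy power $\nu$ and
$\varepsilon\in(0,1)$, both independent of $g$, such that
$\nu\ge\frac\varepsilon p\sum_i\delta_{s_i}$. Let $\operatorname{osc}(g)$ be the
oscillation of $\varphi$ on $H_vg$. From $\varphi(hg)=\sum_s\nu(s)\varphi(hgs)$ we
infer
\[
\operatorname{osc}(g)\le(1-\varepsilon)\max_{s\in\supp\nu}\operatorname{osc}(gs).
\]
On the other hand, $\operatorname{osc}(g)\le2\max_i|\varphi(h_ig)|$ grows at most
polynomially. Iterating the inequality gives $\operatorname{osc}=0$.
\end{proof}

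We may now view $\varphi^v_x$ as a harmonic function on $Y_v$. It satisfies the
cocycle identity
\begin{equation}\label{e:cocycle}
\varphi^v_{xx'}(y)=\varphi^v_x(x'y)+\varphi^v_{x'}(y).
\end{equation}
Choose $r_0$ such that each coset of $K$ in $G$ contains an element of length at
most $r_0$. Set $r_1:=r_0+2$ and
\[
A_v:=\max\big\{|\varphi_x^v(y)|,\ x\in K,\ \ell(x)\le2r_1,\ y\in Y_v(r_1+2)\big\}.
\]

\begin{lemma}\label{l:primitive}
There is $f_v:Y_v\to\R$ such that $\Delta f_v$ is constant,
\begin{equation}\label{e:primitive}
f_v(xy)-f_v(y)=\varphi^v_x(y),\quad\text{for all } x\in K \text{ and } y\in Y_v,
\end{equation}
and $|\nabla f_v|\le CA_v/L$ on $Y_v(r_0)$.
\end{lemma}

\begin{proof}
We drop the index $v$. Each $K$-orbit meets $Y(r_0)$, and it meets $Y(r_1)$ in
boundedly many points. Hence
\[
\chi(y):=\frac{\psi_{r_0}(y)}{\sum_{x\in K}\psi_{r_0}(xy)}
\]
satisfies $\sum_x\chi(xy)=1$ and $|\nabla\chi|\le C/L$. Both $\chi$ and
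$|\nabla\chi|$ vanish outside $Y(r_1)$. Set
\[
F(y):=-\sum_{x\in K}\chi(xy)\varphi_x(y).
\]
By \eqref{e:cocycle}, the function $F$ satisfies \eqref{e:primitive}. For
$y\in Y(r_1)$, only the $x$ with $\ell(x)\le2r_1$ contribute to $|\nabla F|(y)$.
Thus
\[
|\nabla F|(y)\le C\sum_{\ell(x)\le2r_1}
\Big(|\nabla\varphi_x|(y)+\frac{|\varphi_x(y)|}L\Big),
\]
and Lemma \ref{l:elliptic} b) yields
\begin{equation}\label{e:energyF}
\sum_{Y(r_1)}|\nabla F|^2\le\frac{CA^2}L.
\end{equation}

Since the $\varphi_x$ are harmonic, $\Delta F$ is a function on $\overline Y$. Let
$e$ be its mean value. Let $w:\overline Y\to\R$ be the solution of
$\Delta w=e-\Delta F$ with zero mean. We lift $w$ to $Y$. Then $F+w$ satisfies
\eqref{e:primitive} and $\Delta(F+w)=e$. It remains to estimate $e$ and $w$.

For a function $\phi$ on $\overline Y$ we have
$\sum_{\overline Y}\phi=\sum_Y\chi\phi$. Therefore, by \eqref{e:energyF},
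\[
L|e|\le\Big|\sum_Y\chi\,\Delta F\Big|=|\Ec(F,\chi)|\le\frac{CA}L.
\]
Let $E$ be the energy of $w$ on $\overline Y$. Two points of $\overline Y$ are
joined by a simple path of at most $16L$ steps in $\supp\mu$, so
$\max|w|^2\le CLE$. The projection $Y(r_1)\to\overline Y$ has bounded fibers, so
$\sum_{Y(r_1)}|\nabla w|^2\le CE$. These two bounds give
$\sum_Y|\nabla(\chi w)|^2\le CE$. As $w$ has zero mean, we deduce
\[
E=\sum_{\overline Y}w\,\Delta w=-\sum_Y\chi w\,\Delta F=-\Ec(F,\chi w)
\le CA\sqrt{E/L}.
\]
Hence $E\le CA^2/L$. Together with \eqref{e:energyF} and the Cauchy--Schwarz
inequality, this gives $\sum_{Y(r_1)}|\nabla(F+w)|\le CA$. By Lemma
\ref{l:elliptic} c), the function $f_v:=F+w$ has the required gradient bound.
\end{proof}

\subsection{The lower bound}
We now sum over the vertices of the level.

\begin{proposition}\label{p:lower}
Let $f$ be a non-constant additive harmonic function of at most polynomial growth.
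Then $\liminf_{R\to\infty}R^{-\alpha}M_f(R)>0$.
\end{proposition}

\begin{proof}
Left translations preserve the assumptions, so we may suppose that
$|\nabla f|(1)>0$. Lift the functions $f_v$ to $G$. Since $w*K\subset H_v$ for
$w\in T_k\setminus\{v\}$, equation \eqref{e:primitive} shows that $f-\sum_vf_v$ is a
function on the finite set $K_k\backslash G$. Its Laplacian is constant, so the
function itself is constant. Lemma \ref{l:primitive} gives
\begin{equation}\label{e:gradient}
|\nabla f|(1)\le\frac CL\sum_{v\in T_k}A_v.
\end{equation}

Left multiplication by $K_k$ changes each section at level $k$ freely within its
$K$-coset. So there is a set $Q$ of representatives of $K_k\backslash G$ whose
sections at level $k$ have length at most $r_0$. For $q\in Q$, set
\[
a_v(q):=\max\big\{|f((v*x)q)-f(q)|,\ x\in K,\ \ell(x)\le4r_1+2\big\}.
\]
Let $y\in Y_v(r_1+4)$ lie in the $K$-orbit of $(vq,q|_v)$. Then $y=x'(vq,q|_v)$
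with $\ell(x')\le2r_1+2$. By \eqref{e:cocycle}, we have
$|\varphi^v_x(y)|\le2a_v(q)$ whenever $\ell(x)\le2r_1$. The map
$K_k\backslash G\to\overline Y_v$ is $G$-equivariant, so it is onto and its fibers
have equal size. Each of the at most $16L$ orbits meets $Y_v(r_1+4)$ in boundedly
many points. With Lemma \ref{l:elliptic} a), we get
\begin{equation}\label{e:Av}
A_v\le\frac CL\max_{\ell(x)\le2r_1}\sum_{Y_v(r_1+4)}|\varphi_x^v|
\le\frac C{\#Q}\sum_{q\in Q}a_v(q).
\end{equation}

Fix $q\in Q$ and let $x_v$ realize the maximum in $a_v(q)$. Split
$T_k=V_+\sqcup V_-$ according to the sign of $f((v*x_v)q)-f(q)$, and set
$g_\pm:=\prod_{v\in V_\pm}(v*x_v)\,q$. By \eqref{e:additive},
\[
\sum_{v\in T_k}a_v(q)=f(g_+)-f(g_-).
\]
The sections of $g_\pm$ at level $k$ have bounded length. Proposition
\ref{p:length} thus bounds the right hand side by $2M_f(C\lambda^k)$. Recalling
\eqref{e:gradient} and \eqref{e:Av}, we arrive at
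\[
2^k\,|\nabla f|(1)\le C\,M_f(C\lambda^k),
\]
for all large $k$. Since $2^k=(\lambda^k)^\alpha$ and $M_f$ is non-decreasing, the
proposition follows.
\end{proof}

Propositions \ref{p:additive} and \ref{p:lower} together give our first main
result.

\begin{theorem}\label{t:liouville}
Let $\mu$ be an admissible measure on the first Grigorchuk group and let $f$ be
$\mu$-harmonic. If
\[
M_f(R)=o\big((R/\log R)^\alpha\big),\quad\text{as } R\to\infty,
\]
then $f$ is constant.
\end{theorem}

\section{Construction of sublinear harmonic functions}\label{s:construction}

A single vertex of the tree can be moved at linear speed along its Schreier graph,
but most vertices cannot be moved at this speed simultaneously. We exploit this by
averaging the potentials of Section \ref{s:walk}. We first compare the distances
on different levels.

\begin{lemma}\label{l:distance}
Let $k\ge1$, let $v,v'\in T_k$ and let $w,w'$ be vertices of the same level. Then
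\[
2^k\big(\operatorname{dist}(w,w')-1\big)\le\operatorname{dist}(vw,v'w')
\le2^k\big(\operatorname{dist}(w,w')+1\big).
\]
Moreover, for $g\in G$ and $n$ large enough, depending on $g$,
\begin{equation}\label{e:displacement}
2^{-n}\sum_{w\in T_n}\operatorname{dist}\big(vw,(vw)g\big)
\le C\min\big(\ell(g),\,2^{k(1-\alpha)}\ell(g)^\alpha\big).
\end{equation}
\end{lemma}

\begin{proof}
If $(vw)s=v'w'$, then $s|_v$ maps $w$ to $w'$, and \eqref{e:contr1} gives the lower
bound. By (G6), a generator which moves a vertex of $T_k$ has a trivial section
there. So the set $T_kw$ is connected, and it has $2^k$ points. Also by (G6), every
generator is a section at level $k$ of a generator. So $T_kw$ and $T_kw'$ are
adjacent whenever $w$ and $w'$ are. This gives the upper bound.

The left hand side of \eqref{e:displacement} is at most $\ell(g)$, which settles
the case $\ell(g)\le2^k$. Otherwise $\ell(g|_v)\le2^{1-k}\ell(g)$, by
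\eqref{e:contr1}. For $i\le n$, we apply the upper bound at level $k+i$, and then
\eqref{e:contr2} to $g|_v$. The left hand side of \eqref{e:displacement} is at most
\[
2^{k+i}\Big(1+2^{-i}\sum_{u\in T_i}\ell(g|_{vu})\Big)
\le C2^{k+i}\big(1+\lambda^{-i}2^{-k}\ell(g)\big).
\]
We take the least $i$ with $\lambda^i\ge2^{-k}\ell(g)$, for which
$2^i\le2(2^{-k}\ell(g))^\alpha$.
\end{proof}

\begin{theorem}\label{t:existence}
Let $\mu$ be an admissible measure on the first Grigorchuk group and let
$\beta\in[\alpha,1)$. There is a $\mu$-harmonic function $f$ such that
\[
\gamma R^\beta\le M_f(R)\le CR^\beta,\quad\text{for all large } R.
\]
\end{theorem}

\begin{proof}
The group $K$ has at most $16$ orbits on each level. We can therefore fix $x\in K$
and a vertex $w_0$ with $\operatorname{dist}(w_0,w_0x)$ as large as we wish. For
$j\ge0$, set $v_j:=1^j0$ and $g_j:=v_j*x$. By \eqref{e:sigma} we have
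$g_j=\sigma^j(g_0)$. The substitution $\sigma$ doubles the number of letters $a$ and
creates one other letter for each of them. Hence
\begin{equation}\label{e:gj}
\ell(g_j)\le C2^j.
\end{equation}

For $n\ge1$, write $u:=u_{j+1+n}$ and define
\[
f_{j,n}(g):=2^{-n}\sum_{w\in T_n}\epsilon_w\Big(u\big((v_jw)g\big)-u(v_jw)\Big),
\]
where the signs $\epsilon_w=\pm1$ make all terms non-negative at $g=g_j$. The
function $\Delta u$ is supported on two vertices and $g$ permutes the level, so
$|\Delta f_{j,n}|\le2^{1-n}$. By Lemma \ref{l:potential}, we have
$|f_{j,n}(g)|\le C\ell(g)$. Along a subsequence in $n$, the functions $f_{j,n}$
converge pointwise to a harmonic function $f_j$. By \eqref{e:displacement},
\begin{equation}\label{e:fj}
|f_j(g)|\le C\min\big(\ell(g),\,2^{j(1-\alpha)}\ell(g)^\alpha\big).
\end{equation}

A fixed proportion of the words $w\in T_n$ begin with $w_0$, and these satisfy
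$\operatorname{dist}(w,wx)\ge\operatorname{dist}(w_0,w_0x)$. If the latter distance
was chosen large enough, the lower bounds of Lemmas \ref{l:distance} and
\ref{l:potential} show that the corresponding terms of $f_{j,n}(g_j)$ are at least
$\gamma2^j$. For $i\neq j$, the element $g_i$ fixes all vertices below $v_j$. Thus
\begin{equation}\label{e:values}
f_j(g_j)\ge\gamma2^j\quad\text{and}\quad f_j(g_i)=0,\ \text{ for } i\neq j.
\end{equation}
The constants in \eqref{e:gj}, \eqref{e:fj} and \eqref{e:values} are independent of
$j$.

Suppose first that $\beta=\alpha$ and take $f:=f_0$. It is non-constant by
\eqref{e:values}, and \eqref{e:fj} is the upper bound. The two elements of $K$ which
multiply $g$ in \eqref{e:second} have disjoint supports in the tree. So each term of
$f_{0,n}$ is additive, and so is $f_0$. Proposition \ref{p:lower} gives the lower
bound.

Suppose now that $\alpha<\beta<1$ and take $f:=\sum_{j\ge0}2^{-j(1-\beta)}f_j$. By
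\eqref{e:fj}, the series converges pointwise to a harmonic function, and
\[
M_f(R)\le C\sum_{2^j\le R}2^{j(\beta-\alpha)}R^\alpha
+C\sum_{2^j>R}2^{-j(1-\beta)}R\le CR^\beta.
\]
By \eqref{e:values} we have $f(g_j)\ge\gamma2^{j\beta}$, and \eqref{e:gj} yields the
lower bound.
\end{proof}

Define the \emph{growth exponent} of a non-zero function $f$ as
$\limsup_{R\to\infty}\log M_f(R)/\log R$. From Theorems \ref{t:liouville} and
\ref{t:existence} we obtain:

\begin{corollary}\label{c:exponents}
For every admissible measure on the first Grigorchuk group, a number $\beta<1$ is
the growth exponent of a non-constant harmonic function if and only if
$\beta\ge\alpha$. In particular, the least exponent is attained, does not depend on
the measure, and is not followed by a gap.
\end{corollary}

\appendix
\section{Elliptic estimates at a one-dimensional scale}\label{s:appendix}

We prove Lemma \ref{l:elliptic}. For $0\le i\le L$, set
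\[
U_i:=\{y\in Y_v,\ \operatorname{dist}(y,Y_v(r))\le i\}\subset Y_v(r+2).
\]
These sets have at most $C_rL$ points. Let $i$ run through the positive multiples
of $D$ which do not exceed $L$. There are at least $L/(2D)$ of them, and the shells
$U_i\setminus U_{i-D}$ are disjoint.

\begin{proof}[Proof of {\rm a)}]
The graph $Y_v$ is infinite and connected, and the $\mu$-neighbors of $U_{i-D}$ lie
in $U_i$. By the maximum principle,
\[
\max_{Y_v(r)}|\varphi|\le\sum_{U_i\setminus U_{i-D}}|\varphi|.
\]
It remains to average over $i$.
\end{proof}

\begin{proof}[Proof of {\rm b)}]
Let $\psi=\psi_r$ be given by \eqref{e:cutoff}. Expanding the squares gives the
ground state formula
\[
\Ec(\psi\varphi,\psi\varphi)=\Ec(\varphi,\psi^2\varphi)
+\frac12\sum_{y,s}\mu(s)\varphi(y)\varphi(ys)\big(\psi(y)-\psi(ys)\big)^2.
\]
The first term on the right vanishes, since $\varphi$ is harmonic. The second one is
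at most $C_rL\cdot L^{-2}\max_{Y_v(r+2)}|\varphi|^2$. As $\psi=1$ on $Y_v(r)$ and on
its $\mu$-neighbors, the left hand side is at least
$\gamma\sum_{Y_v(r)}|\nabla\varphi|^2$.
\end{proof}

\begin{proof}[Proof of {\rm c)}]
Let $y\in Y_v(r)$ and $s\in\supp\mu$. Up to changing the sign of $\varphi$, we may
assume that $\varphi(y)>\varphi(ys)$. Apply \eqref{e:green} to
$A:=\{z\in U_i,\ \varphi(z)\ge\varphi(y)\}$. The edges going from $A$ to
$U_i\setminus A$ give non-negative terms, and $(y,ys)$ is one of them. The edges
which leave $U_i$ start in $U_i\setminus U_{i-D}$. Hence
\[
\mu(s)\big(\varphi(y)-\varphi(ys)\big)\le|e|\,\#U_i
+\sum_{U_i\setminus U_{i-D}}|\nabla\varphi|,
\]
and we average over $i$ once more.
\end{proof}

\end{document}
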